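\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}

\title[Smooth solutions under finite bunching]{Smooth solutions of the cohomological equation under finite bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Let $f\colon M\to M$ be a $C^\infty$ diffeomorphism of a closed connected manifold and let $\phi\in C^\infty(M)$. A solution of the \emph{cohomological equation}
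\begin{equation}\label{e=coh}
\phi=\Phi\circ f-\Phi+c
\end{equation}
consists of a constant $c$ and a function $\Phi$, the \emph{transfer function}. Dynamical arguments usually produce a $\Phi$ that is only continuous or measurable, while applications to rigidity need $\Phi$ to be as smooth as the data. For Anosov diffeomorphisms, every continuous solution is $C^\infty$ \cite{L,LMM,J}. We prove the same for the accessible members of a $C^1$-open class of partially hyperbolic diffeomorphisms. This class contains the classical conservative examples, and the center may have any dimension.

Recall that $f$ is \emph{partially hyperbolic} if there is a $Tf$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ in which $E^s\neq0$ is uniformly contracted, $E^u\ne0$ is uniformly expanded, and the rates on $E^c$ lie strictly in between. The bundles $E^s$ and $E^u$ are tangent to foliations $\W^s$ and $\W^u$. An \emph{$su$-path} is made of finitely many legs, each inside a leaf of one of these foliations, and $f$ is \emph{accessible} if any two points are joined by an $su$-path. To a stable leg and to an unstable leg from $x$ to $y$ one assigns, respectively, the numbers
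\[
\sum_{n\ge0}\big(\phi(f^ny)-\phi(f^nx)\big)\qquad\text{and}\qquad\sum_{n\ge1}\big(\phi(f^{-n}x)-\phi(f^{-n}y)\big).
\]
Their sum along an $su$-loop $\gamma$ is the \emph{periodic cycles functional} $PCF_\gamma(\phi)$ of Katok and Kononenko \cite{KK}. The general theory of \eqref{e=coh} in this setting is due to Wilkinson. For smooth data it reads as follows.

\begin{theorem}[{\cite[Theorem A]{W}}]\label{t=W}
Let $f$ be $C^\infty$, partially hyperbolic and accessible, and let $\phi$ be $C^\infty$.
\begin{enumerate}
\item Equation \eqref{e=coh} has a continuous solution if and only if $PCF_\gamma(\phi)=0$ for all $su$-loops $\gamma$.
\item Continuous solutions are H\"older continuous.
\item If $f$ is center bunched and preserves volume, each measurable solution agrees almost everywhere with a continuous one.
\item If $f$ is strongly $r$-bunched, continuous solutions are $C^r$.
\end{enumerate}
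\end{theorem}

Strong $r$-bunching asks, roughly, that the $r$th powers of the center rates be dominated by the stable and unstable rates; center bunching is a condition of this type with $r=1$. Thus part (4) gives a $C^\infty$ solution only when the center Lyapunov exponents of \emph{every} invariant measure vanish. That hypothesis is fragile, since a small perturbation can create a nonzero exponent \cite{SW,BB}. Near a system with isometric center one obtains $C^r$ solutions on a neighborhood that shrinks as $r$ grows \cite[Corollary 0.2]{W}. The limitation is built into the method. The proof moves derivatives of $\Phi$ by stable and unstable holonomies, and these are in general only as smooth in the center direction as the bunching allows.

We show that a fixed, finite amount of bunching already forces infinite smoothness.

\begin{definition}\label{d=nn}
Let $m=\dim M$. A partially hyperbolic diffeomorphism $f$ is \emph{nearly neutral} if there are a Riemannian metric and constants $0<\lambda<\Lambda$ such that, with
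\[
\chi=\frac{\lambda^2}{10^4\,m^2\Lambda},
\]
we have $e^{-\chi}<|\det Tf|<e^{\chi}$ and, for unit vectors $v$,
\begin{align*}
e^{-\Lambda}&<\|Tf\,v\|<e^{-\lambda}&&\text{if }v\in E^s,\\
e^{-\chi}&<\|Tf\,v\|<e^{\chi}&&\text{if }v\in E^c,\\
e^{\lambda}&<\|Tf\,v\|<e^{\Lambda}&&\text{if }v\in E^u.
\end{align*}
\end{definition}

This condition is $C^1$-open and implies center bunching. It allows center exponents of either sign, and it requires neither an invariant volume nor a center foliation.

\begin{main}\label{t=main}
Let $f$ be a $C^\infty$, accessible, partially hyperbolic diffeomorphism, some iterate of which is nearly neutral. Let $\phi$ be $C^\infty$.

\smallskip
{\bf I. Smoothness of solutions.} Every continuous solution of \eqref{e=coh} is $C^\infty$.

\smallskip
{\bf II. Measurable rigidity.} If $f$ preserves volume, every measurable solution of \eqref{e=coh} agrees almost everywhere with a $C^\infty$ solution.

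\smallskip
{\bf III. Cohomological stability.} Equation \eqref{e=coh} has a $C^\infty$ solution if and only if $PCF_\gamma(\phi)=0$ for all $su$-loops $\gamma$. The space of coboundaries $\{\Phi\circ f-\Phi:\Phi\in C^\infty(M)\}$ is closed in $C^\infty(M)$.
\end{main}

\begin{corollary}\label{c=open}
Let $f_0$ be a volume-preserving partially hyperbolic diffeomorphism whose center exponents vanish for all invariant measures. Then $f_0$ has a $C^1$-neighborhood $\mathcal U$ such that the conclusions of Theorem~\ref{t=main} hold for every accessible $C^\infty$ diffeomorphism in $\mathcal U$.
\end{corollary}

One can take for $f_0$ the time-one map of a volume-preserving Anosov flow or of a frame flow in negative curvature, a compact group extension of a volume-preserving Anosov diffeomorphism, or a partially hyperbolic affine map of a compact homogeneous space (with $E^c$ corresponding to the eigenvalues of modulus one). Many of these are stably accessible \cite{BPW,BW1,PS}. For those, the $C^\infty$ Liv\v sic theorem holds for \emph{every} $C^1$-nearby smooth diffeomorphism, conservative or not.

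The method also applies to noncommutative cocycles.

\begin{corollary}\label{c=group}
Let $f$ be as in Theorem~\ref{t=main}, let $G$ be a compact Lie group, and let $\phi_1,\phi_2\colon M\to G$ be $C^\infty$. Every H\"older map $\Phi\colon M\to G$ with $\Phi(fx)=\phi_1(x)\Phi(x)\phi_2(x)^{-1}$ is $C^\infty$.
\end{corollary}

We do not remove bunching altogether: Theorem~\ref{t=main} does not cover every accessible system, nor every center bunched one. Besides \cite{W}, the closest earlier results are the following.

\begin{itemize}
\item Katok and Kononenko \cite{KK} introduced the stability problem of part III for partially hyperbolic systems. Their $C^\infty$ theorem assumes local accessibility and smooth bundles $E^s$ and $E^u$. De la Llave \cite{dlL} also relies on transverse regularity of these bundles.
\item Veech \cite{V} and Dolgopyat \cite{D} treated toral automorphisms and compact group extensions, where all center exponents vanish. Dolgopyat gave a smooth coboundary whose transfer function is continuous but not $C^1$. His example is not accessible, and it shows that accessibility is needed in Theorem~\ref{t=main}.
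\item For group-valued cocycles, smoothness over Anosov systems was studied by Ni\c tic\u a and T\"or\"ok \cite{NT}, and continuity over accessible systems by Kalinin and Sadovskaya \cite{KS}.
\item Recent $C^\infty$ bootstrapping arguments, such as that of Leguil, Xu and Zhang \cite{LXZ}, still pass through $r$-bunching for all $r$.
\end{itemize}

\section{Techniques in the proof of Theorem~\ref{t=main}}\label{s=tech}

A transfer function is always \emph{uniformly smooth along the leaves} of $\W^s$ and $\W^u$, meaning that its leafwise derivatives of each order are bounded on $M$. In the Anosov case, Journ\'e's lemma \cite{J} then gives smoothness. Our main technical result is a version of that lemma for invariant graphs, in which accessibility replaces transversality.

\begin{main}\label{t=graph}
Let $f$ be $C^\infty$, accessible and nearly neutral. Let $\Phi\colon M\to\RR^d$ be H\"older continuous and uniformly smooth along the leaves of $\W^s$ and $\W^u$. Suppose that
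\[
\Phi(fx)=F(x,\Phi(x))
\]
for a $C^\infty$ map $F\colon M\times\RR^d\to\RR^d$, and that $A(x)=\partial_2F(x,\Phi(x))$ is invertible with $\|A(x)\|\,\|A(x)^{-1}\|\le e^\chi$ for all $x$. Then $\Phi$ is $C^\infty$.
\end{main}

When $d=1$, the only condition on $F$ is that $A$ does not vanish.

Suppose that $\Phi$ is not smooth. In Section~\ref{s=diff} we choose scales $\delta_k\to0$ at which $\Phi$ is least regular. Normalized high-order differences of $\Phi$ at these scales have a nonzero limit $g$, the \emph{blow-up}, which depends on a vector and on a microscopic position. If $g$ is invariant under the \emph{linear} holonomies of the center bundle, then accessibility makes it independent of the microscopic position, and this forces $g=0$. This last step is a form of the homogeneity argument in \cite{W}.

The difficulty is the invariance. Below the bunching threshold it comes from a convergent series. Above the threshold the series diverges, and we replace it by three facts.

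First, $g$ is smooth along each stable leaf and grows at a finite exponential rate $\beta$ on the preimages of local leaves. This is proved in Section~\ref{s=leaf} by interpolating on a grid of true leaves. Either $\beta<\lambda/2$, and then $g$ is invariant, or $g$ behaves like a nonconstant polynomial. Its degree cannot be bounded in terms of $f$ alone.

Second, $g$ is bounded wherever the linear holonomy is bounded. In Section~\ref{s=rec} we show by a volume count that this happens on a large part of certain stable leaves, and that such leaves cross \emph{every} unstable leaf densely.

Third, a smooth function that is small on a large part of a ball is fairly small on the whole ball. The resulting inequality is homogeneous in $\beta$, so it excludes all degrees at once (Section~\ref{s=sat}). This is why one bunching condition serves for every order of differentiability.

Several tools are borrowed. Interpolation on grids of leaves comes from Journ\'e \cite{J}; linear holonomies and the Baire argument of Section~\ref{s=end} from Avila, Santamaria and Viana \cite{ASV}; and the counting in Section~\ref{s=rec} from the volume lemma of Bowen and Ruelle \cite{BR}. The discs of Lemma~\ref{l=disc} play the role of the fake foliations of Burns and Wilkinson \cite{BW2}. The scales $\delta_k$ are analogues of P\'olya peaks. Polynomial behavior along strong leaves also underlies the work of Tsujii and Zhang \cite{TZ}.

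\section{Nearly neutral diffeomorphisms}\label{s=prelim}

In Sections~\ref{s=prelim}--\ref{s=end}, except in \S\ref{ss=deduce}, the objects $f,\Phi,F,A$ are as in Theorem~\ref{t=graph}. We state results for $\W^s$. Their counterparts for $\W^u$ follow by reversing time.

\subsection{Notation}

Embed $M$ in $\RR^p$, where $p=2m+1$, so that points and tangent vectors can be subtracted. Rescale the metric so that the splitting is nearly constant in exponential charts of radius $10$. Write $E^{cu}=E^c\oplus E^u$, and let $\W^s_r(x)$ be the ball of radius $r$ about $x$ in its leaf. Put
\[
\theta=\frac{\lambda}{4\Lambda},\qquad \sigma=\frac1{48p^2},\qquad\text{so that}\qquad \chi\le\frac{\theta\sigma\lambda}{8}.
\]

The notation $a\lesssim b$, or $a=O(b)$, means $|a|\le Cb$, where $C$ does not depend on the points, scales or times involved. It may depend on the order of differentiation. We write $\|\cdot\|_N$ for the $C^N$ norm, computed on leaves with covariant derivatives. On $M$ and on unit balls of leaves we have
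\begin{equation}\label{e=interp}
\|G\|_N\lesssim\|G\|_0^{1-N/N'}\|G\|_{N'}^{N/N'}\qquad(N\le N').
\end{equation}

We use the following standard facts \cite{HPS,PSW}. The bundles $E^s,E^c,E^u$ are $\theta$-H\"older. Local stable leaves are uniformly $C^\infty$ and depend continuously on the base point in the $C^\infty$ topology. Along a local stable leaf, every derivative of $f^n$ of positive order is $O(e^{-\lambda n})$.

\subsection{Linear holonomies}

Let $\Pi_x$ and $\Pi^{cu}_x$ be the projections of $\RR^p$ onto $E^c_x$ and $E^{cu}_x$, along the remaining bundles and the normal space of $M$. Set
\[
a_n(x)=T_xf^n\circ\Pi_x\quad(n\in\mathbb Z),\qquad A_n(x)=A(f^{n-1}x)\cdots A(x)\quad(n\ge0).
\]
Then $a_n$ is a $\theta$-H\"older cocycle with $\|a_n\|\lesssim e^{\chi|n|}$, and $\|A_n\|\|A_n^{-1}\|\le e^{\chi n}$. For $y\in\W^s(x)$ define
\[
H_{x,y}=\lim_{n\to\infty}a_{-n}(f^ny)\,a_n(x)\big|_{E^c_x},\qquad P_{x,y}=\lim_{n\to\infty}A_n(y)^{-1}A_n(x).
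\]
For $y\in\W^s_1(x)$, telescoping shows that the first limit exists and that, on $E^c_x$,
\begin{equation}\label{e=H}
\|a_{-n}(f^ny)a_n(x)-H_{x,y}\|\lesssim e^{(2\chi-\theta\lambda)n}d(x,y)^\theta\qquad(n\ge0).
\end{equation}
Since $A$ is Lipschitz along leaves, consecutive terms of the second sequence differ by a factor $I+O(e^{(\chi-\lambda)n})$. So this sequence converges too, and its terms and their inverses are uniformly bounded. The maps $H_{x,y}\colon E^c_x\to E^c_y$ and $P_{x,y}$ are invertible and compose along a leaf. They are continuous on pairs at bounded leaf distance, and
\[
H_{fx,fy}\,Tf=Tf\,H_{x,y},\qquad P_{fx,fy}A(x)=A(y)P_{x,y}.
\]

\subsection{Center-unstable discs}

\begin{lemma}\label{l=disc}
There is $r_0>0$ with the following property. Let $d(x,y)\le1$, and let $\Sigma$ be the unit disc centered at $y$ that is parallel to $E^{cu}_x$ in the exponential chart at $x$. For every $n\geq 0$, the set $f^n(\Sigma)$ contains a disc through $f^ny$ which, in the exponential chart at $f^ny$, is a graph of slope at most $1$ over the ball of radius $r_0e^{-2\chi n}$ in $E^{cu}$. The graph parametrization $\iota$ satisfies
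\[
\|D^j(f^{-i}\circ\iota)\|\lesssim e^{2j\chi n}\qquad(0\le i\le n,\ j\ge1).
\]
\end{lemma}

\begin{proof}
Use the exponential chart at $f^iy$, with unit length rescaled to $r_0e^{-2\chi i}$. In these charts the linear part of $f$ is $e^{2\chi}Tf$. It expands $E^{cu}$ by at least $e^\chi$ and contracts $E^s$ by at least $e^{2\chi-\lambda}$. The nonlinear part is uniformly bounded in every $C^j$ norm, and is $C^1$-small if $r_0$ is small. For such a uniformly hyperbolic sequence, the graph transform keeps graphs over the unit ball of $E^{cu}$ bounded in every $C^j$ norm \cite{HPS}. The inverse maps between consecutive graphs are uniform contractions with bounded derivatives, so their compositions have uniformly bounded derivatives. Undoing the rescaling gives the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{t=main} and its corollaries from Theorem~\ref{t=graph}}\label{ss=deduce}

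A solution of \eqref{e=coh} solves an equation of the same type for each iterate of $f$. For parts I and II we may therefore assume that $f$ is nearly neutral. A continuous solution $\Phi$ is H\"older by Theorem~\ref{t=W}. For $y\in\W^s(x)$,
\[
\Phi(y)-\Phi(x)=\sum_{n\ge0}\big(\phi(f^nx)-\phi(f^ny)\big),
\]
and the series converges in every $C^N$ norm on $\W^s_1(x)$, uniformly in $x$. The same holds along $\W^u$. Theorem~\ref{t=graph}, with $F(x,t)=t+\phi(x)-c$, gives part I.

Part II and the first claim of part III now follow from Theorem~\ref{t=W}. The smooth coboundaries form the common kernel of the functionals $PCF_\gamma$ and of one invariant probability measure, so they form a closed subspace.

In Corollary~\ref{c=open}, the vanishing of the exponents gives $\|Tf_0^{\pm k}|_{E^c}\|=e^{o(k)}$ uniformly \cite{Sch}, and the Jacobians of the maps $f_0^k$ are bounded above and below. The inequalities on $E^s$ and $E^u$ hold for $f_0^k$, with $k$ large, with $\lambda$ and $\Lambda$ fixed multiples of $k$. Then $\chi$ is a fixed multiple of $k$ as well. So some $f_0^k$ is nearly neutral, and the same is true of $f^k$ for $f$ near $f_0$.

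In Corollary~\ref{c=group}, pass to an iterate and realize $G$ as a group of orthogonal matrices. Then $F(x,X)=\phi_1(x)X\phi_2(x)^{-1}$ is an isometry in $X$. Along a stable leaf $\Phi(y)=P^1_{x,y}\Phi(x)(P^2_{x,y})^{-1}$, where $P^i$ is the holonomy of $\phi_i$. The $n$th factor in the infinite product for $P^i_{x,y}$ is $I+O(e^{-\lambda n})$ in each $C^N$ norm in $y$. Hence $\Phi$ is uniformly smooth along stable leaves, and likewise along unstable leaves. Theorem~\ref{t=graph} applies. \qed

\section{Finite differences}\label{s=diff}

From now on we assume, for a contradiction, that $\Phi$ is not $C^\infty$. Fix a H\"older exponent $\alpha\in(0,1)$ for $\Phi$, an integer $b\ge2$ with $\Phi\notin C^{b-1}$, and an integer $K\ge(3b+1)(b+1)/\alpha$. Put $\tau=\alpha/(b+2)$. From here on, implied constants may depend on $\alpha$, $b$ and $K$. The exponents $\chi,\theta,\sigma$ do not.

\subsection{The critical scales}

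Let $w(s)=\max\{s^\alpha,s^b\}$, and define
\[
\omega(\delta)=\inf_{\Psi\in C^K(M,\RR^d)}\big(\|\Phi-\Psi\|_0+\delta^K\|\Psi\|_K\big),\qquad
\Omega(\eta)=\sup_{0<\delta\le1}\frac{\omega(\delta)}{w(\delta/\eta)}.
\]

\begin{lemma}\label{l=scale}
Let $0<\eta\le1$.
\begin{enumerate}
\item $\omega(\eta)\le\Omega(\eta)$, $\ \eta^b\lesssim\Omega(\eta)\lesssim\eta^\alpha$, and $\Omega(s\eta)\le w(s)\Omega(\eta)$ for $s>0$.
\item We can write $\Phi=\Psi_\eta+R_\eta$, where
\[
\|R_\eta\|_0\lesssim\Omega(\eta),\qquad |R_\eta(z)-R_\eta(z')|\lesssim\Omega(\eta)\big(d(z,z')/\eta\big)^\alpha,
\]
and where $\eta^i\|\Psi_\eta\|_i$ is $O(\eta^\alpha)$ for $1\le i\le K$ and $O(\Omega(\eta))$ for $b<i\le K$.
\item There is a sequence $\delta_k\to0$ with $\Omega(\delta_k)\le2\omega(\delta_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Mollification gives $\omega(\delta)\lesssim\delta^\alpha$. Also $\omega(1)>0$ and $w(ss')\le w(s)w(s')$. These facts imply (1).

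Choose $\Psi_\eta$ realizing $\omega(\eta)$ up to a factor $2$, and let $\Theta_\eta=\Psi_{\eta/2}-\Psi_\eta$. By \eqref{e=interp},
\begin{equation}\label{e=theta}
\eta^i\|\Theta_\eta\|_i\lesssim\omega(\eta)\qquad(0\le i\le K).
\end{equation}
We have $R_\eta=\sum_{j\ge0}\Theta_{2^{-j}\eta}$ and $\Omega(2^{-j}\eta)\le2^{-j\alpha}\Omega(\eta)$, which gives the bounds on $R_\eta$. If $2^J\eta\in(1/2,1]$, then $\Psi_\eta=\Psi_{2^J\eta}+\sum_{j=1}^J\Theta_{2^j\eta}$. The term of index $j$ contributes $O(2^{-ij}\min\{2^{bj}\Omega(\eta),2^{\alpha j}\eta^\alpha\})$ to $\eta^i\|\Psi_\eta\|_i$, and the first term contributes $O(\eta^i)$. This proves (2).

If $\omega(\eta)/\eta^b$ were bounded, then \eqref{e=theta} would give $\Phi\in C^{b-1}$. So there are $\eta_k$ with $\omega(\eta_k)/\eta_k^b\to\infty$. Choose $\delta_k$ with $2\omega(\delta_k)\ge w(\delta_k/\eta_k)\Omega(\eta_k)$. The right side is at least $\Omega(\delta_k)$, and it is also at least $\delta_k^b\,\omega(\eta_k)/\eta_k^b$. Since $\omega$ is bounded, $\delta_k\to0$.
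\end{proof}

A quantity is \emph{negligible at scale $\eta$} if it is $O(\Omega(\eta)\eta^\eps)$, for some $\eps>0$ independent of $\eta$ and of the points involved.

\subsection{Comparing differences}

An \emph{$\eta$-map} is a smooth map $h\colon U\to M$, defined on a Euclidean ball of bounded radius, such that
\[
\|D^jh\|\lesssim\eta^{(j+1)/2}\qquad(1\le j\le K).
\]
A \emph{test measure} is a finitely supported signed measure $\mu$ on $U$, of bounded total variation, that annihilates the polynomials of degree less than $K$. We write $\langle h,\mu\rangle=\int\Phi\circ h\,d\mu$.

\begin{lemma}\label{l=compare}
Let $h,h'$ be $\eta$-maps with test measures $\mu,\mu'$.
\begin{enumerate}
\item $\langle h,\mu\rangle=O(\Omega(\eta))$.
\item Suppose that $h_*\mu$ has masses $\mu_i$ at points $z_i$ and that $h'_*\mu'$ has masses $\mu_i'$ at points $z_i'$. If $\sum|\mu_i-\mu_i'|\lesssim\kappa$ and $d(z_i,z_i')\lesssim\kappa\eta$, where $\eta\le\kappa\le1$, then $\langle h,\mu\rangle-\langle h',\mu'\rangle=O(\Omega(\eta)\kappa^\tau)$.
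\item For any smooth $\tilde F\colon M\times\RR^d\to\RR^d$ and any $x\in h(U)$,
\[
\int\tilde F(h,\Phi\circ h)\,d\mu=\partial_2\tilde F(x,\Phi(x))\langle h,\mu\rangle+O(\Omega(\eta)\eta^\tau).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1\le r\le1/\eta$, and put $\Psi=\Psi_{r\eta}$ and $R=R_{r\eta}$. By the chain rule,
\[
\|D^j(\Psi\circ h)\|\lesssim\sum_{i=1}^j\|\Psi\|_i\,\eta^{(i+j)/2}.
\]
By Lemma~\ref{l=scale}, this is $O(\eta^\alpha)$ for $1\le j\le K$. Suppose that $j\ge3b+1$. The terms with $i\le b$ are $O(\eta^{b+1/2})$, those with $b<i<j$ are $O(\Omega(\eta)\eta^{1/2})$, and the last is $O(\Omega(\eta)r^{b-j})$. Hence
\begin{equation}\label{e=high}
\|D^j(\Psi\circ h)\|\lesssim\Omega(\eta)(r^{-1}+\eta^{1/2})\qquad(3b+1\le j\le K).
\end{equation}
Taylor's theorem gives
\begin{equation}\label{e=R}
\langle h,\mu\rangle=\int R\circ h\,d\mu+O\big(\Omega(\eta)(r^{-1}+\eta^{1/2})\big).
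\end{equation}
For (1), take $r=1$. In (2), the two integrals of $R$ differ by $O(r^b\Omega(\eta)\kappa^\alpha)$, and we take $r=\kappa^{-\tau}$.

For (3), take $r=\eta^{-\tau}$. Then
\[
\tilde F(h,\Phi\circ h)=\tilde F(h,\Psi\circ h)+\partial_2\tilde F(x,\Phi(x))\,R\circ h+O\big(\Omega(r\eta)(r\eta)^\alpha\big),
\]
and the error term is $O(\Omega(\eta)\eta^\tau)$. In view of \eqref{e=R}, it remains to obtain the same bound for the $K$th derivative of $\tilde F(h,\Psi\circ h)$. This derivative is a sum, with bounded coefficients, of products of derivatives of $h$ and $\Psi\circ h$ of total order $K$. Each factor is $O(\eta^\alpha)$. A factor of order at least $3b+1$ is $O(\Omega(\eta)\eta^\tau)$, by \eqref{e=high} or by the definition of an $\eta$-map. A product with no such factor has at least $K/(3b+1)$ factors, so it is $O(\eta^{b+1})$.
\end{proof}

For $v\in T_xM$, define the $K$th difference
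\[
\Delta(x,v)=\sum_{j=0}^K(-1)^{K-j}\binom Kj\Phi(\exp_x jv).
\]
By Lemma~\ref{l=compare}, $\Delta(x,v)=O(\Omega(|v|))$.

\begin{lemma}\label{l=delta}
Let $v,e\in T_xM$ have norms $O(\eta)$, with $e\in E^s_x\oplus E^u_x$. The following are negligible at scale $\eta$:
\begin{enumerate}
\item $\Delta(fx,Tf\,v)-A(x)\Delta(x,v)$;
\item $\Delta(x,v+e)-\Delta(x,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\eta$-maps $t\mapsto f(\exp_xtv)$ and $t\mapsto\exp_{fx}(t\,Tf\,v)$ differ by $O(\eta^2)$. So (1) follows from parts (2) and (3) of Lemma~\ref{l=compare}.

For (2) we may assume that $e\in E^s_x$. Let $\Phi_x=\Phi\circ\exp_x$. For $u\in T_xM$, let $S_u$ be translation by $u$, acting on functions, and let $\nabla_u=S_u-1$. Put $J=\lfloor\eta^{-\theta\tau/(K+2)}\rfloor$.

If $|q|\lesssim J\eta$, the curve $t\mapsto\exp_x(q+te)$, $0\le t\le K$, stays within $O(\eta(J\eta)^\theta)$ of a geodesic of speed $O(\eta)$ in a stable leaf. The $K$th difference of $\Phi$ along that geodesic is $O(\eta^K)$. By Lemma~\ref{l=compare},
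\[
\nabla_e^K\Phi_x(q)=O\big(\Omega(\eta)(J\eta)^{\theta\tau}\big)=O\big(\Omega(\eta)J^{-K-1}\big).
\]
Now let $Q=\nabla_{u_1}\cdots\nabla_{u_{K-1}}\Phi_x$, where $|u_i|\lesssim\eta$. Since $K-1>b$, Lemma~\ref{l=scale}(2) gives $Q=O(\Omega(\eta))$. For $|q|\lesssim\eta$, the sequence $Q(q+je)$, $0\le j\le J$, has $K$th differences $O(\Omega(\eta)J^{-K-1})$. It therefore differs by $O(\Omega(\eta)/J)$ from a polynomial in $j$ of degree less than $K$. This polynomial is $O(\Omega(\eta))$ on $[0,J]$, so its increments are $O(\Omega(\eta)/J)$. Thus $\nabla_eQ(q)$ is negligible.

Finally, $\nabla_{v+e}=\nabla_v+S_v\nabla_e$. So $(\nabla_{v+e}^K-\nabla_v^K)\Phi_x(0)$ is a bounded sum of terms of the form $\nabla_eQ(q)$.
\end{proof}

The equation for $\Phi$ will be used only through Lemma~\ref{l=delta}(1), which is symmetric under time reversal.

\section{Differences along stable leaves}\label{s=leaf}

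The function $y\mapsto\Delta(y,H_{x,y}v)$ on a stable leaf need not be differentiable. We show that it is smooth up to a negligible error. The idea is to move each of its nodes along a true stable leaf, and to adjust the weights so that polynomials are still annihilated.

\begin{lemma}\label{l=grid}
Let $v\in E^c_x$, with $\eta=|v|>0$ small. There is a smooth function $G$ on $\W^s_1(x)$ such that $\|G\|_N\lesssim1$ for every $N$, and such that $G(y)-\Delta(y,H_{x,y}v)$ is negligible at scale $\eta$.
\end{lemma}

\begin{proof}
Let $n$ be the least integer with $e^{-\lambda n}\le\eta^3$. Then $e^{\chi n}\lesssim\eta^{-\theta/100}$.

\smallskip
\noindent{\bf Step 1: coordinates on transversals.}
Let $L\colon E^{cu}_x\to E^{cu}_{f^nx}$ be the linear map that equals $\eta\,Tf^n$ on $E^c_x$, and equals $\eta e^{-\chi n}$ times an isometry from $E^u_x$ to $E^u_{f^nx}$. Thus $\|L\|\lesssim\eta e^{\chi n}$ and $\|L^{-1}\|\lesssim\eta^{-1}e^{\chi n}$. Define
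\[
Y\colon M\to E^{cu}_x,\qquad Y(z)=L^{-1}\Pi^{cu}_{f^nx}(f^nz).
\]
Let $U$ be the ball of radius $2K$ in $E^{cu}_x$. For $y\in\W^s_1(x)$, let $\Sigma_y$ be the disc of Lemma~\ref{l=disc} that is centered at $y$ and parallel to $E^{cu}_x$. We have $d(f^nx,f^ny)\le\eta^3$ and $\|L\|=o(e^{-2\chi n})$. So Lemma~\ref{l=disc} and the inverse function theorem give an embedding $h_y\colon U\to\Sigma_y$, depending continuously on $y$, with
\[
h_y(0)=y,\qquad Y(h_y(\zeta))=Y(y)+\zeta,\qquad\|D^jh_y\|\lesssim(\eta e^{3\chi n})^j.
\]
For $j\ge2$ the last bound is $O(\eta^{(j+1)/2})$.

To estimate the first derivative, let $\zeta$ be a unit vector and let $u=Dh_y(0)\zeta$. Then $\Pi^{cu}_{f^nx}Tf^nu=L\zeta$ and $|Tf^nu|\lesssim|L\zeta|$. The splittings at $f^nx$ and $f^ny$ differ by $O(\eta^{3\theta})$, and $\|Tf^{-n}|_{E^{cu}}\|\lesssim e^{\chi n}$. If $\zeta\in E^u_x$, it follows that $\Pi^{cu}_yu=O(\eta)$. If $\zeta\in E^c_x$, it follows, using \eqref{e=H}, that
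\begin{equation}\label{e=Dh}
\Pi^{cu}_yu=\eta\,H_{x,y}\zeta+O(\eta^{1+3\theta}e^{2\chi n})=\eta\,H_{x,y}\zeta+O(\eta^{1+\theta}).
\end{equation}
Since $\Sigma_y$ is uniformly transverse to $E^s$, in both cases $u=O(\eta)$. Hence $h_y$ is an $\eta$-map.

\smallskip
\noindent{\bf Step 2: moving the nodes.}
Let $\zeta_j=jv/\eta$ for $0\le j\le K$. Add a fixed configuration $\zeta_{K+1},\dots,\zeta_I$ of points in the unit ball of $E^{cu}_x$, at which interpolation by polynomials of degree less than $K$ is uniquely solvable.

Let $z_i(y)$ be the point where the local stable leaf of $h_x(\zeta_i)$ meets $\Sigma_y$. The maps $z_i$ are uniformly smooth on $\W^s_1(x)$. Put $\zeta_i(y)=Y(z_i(y))-Y(y)$, so that $\zeta_i(x)=\zeta_i$. All derivatives of $f^n$ along local stable leaves are $O(\eta^3)$. Therefore
\begin{equation}\label{e=nodes}
\|\zeta_i(\cdot)-\zeta_i\|_N\lesssim\|L^{-1}\|\eta^3\lesssim\eta\qquad\text{for every }N.
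\end{equation}
In particular $\zeta_i(y)$ stays in the interior of $U$. The set of $y$ for which $z_i(y)=h_y(\zeta_i(y))$ is then open and closed in $\W^s_1(x)$. It contains $x$, so this identity holds for all $y$.

\smallskip
\noindent{\bf Step 3: the weights.}
For $0\le j\le K$, give $\zeta_j(y)$ the weight $\mu_j=(-1)^{K-j}\binom Kj$. By \eqref{e=nodes}, the moments of order less than $K$ of this measure are $O(\eta)$ in every $C^N$ norm. There are unique weights $\mu_i(y)$ at the points $\zeta_i(y)$, $i>K$, that cancel these moments, and they too are $O(\eta)$ in every $C^N$ norm. Let $\mu^y$ be the resulting test measure, and set
\[
G(y)=\langle h_y,\mu^y\rangle=\sum_{i=0}^I\mu_i(y)\,\Phi(z_i(y)).
\]
Each $z_i(y)$ moves in a single stable leaf, so $\|G\|_N\lesssim1$.

Let $u=Dh_y(0)(v/\eta)$. For $j\le K$, the point $z_j(y)$ is within $O(\eta^{3/2})$ of $\exp_y(ju)$. By Lemma~\ref{l=compare}(2), $G(y)-\Delta(y,u)$ is negligible. By \eqref{e=Dh}, $u=H_{x,y}v+e+O(\eta^{1+\theta})$, with $e\in E^s_y$ of norm $O(\eta)$. Lemmas~\ref{l=compare}(2) and~\ref{l=delta}(2) finish the proof.
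\end{proof}

We now use the dynamics to bound the derivatives of $G$ by its natural size.

\begin{proposition}\label{p=leaf}
In Lemma~\ref{l=grid}, the function $G$ can be chosen so that $\|G\|_N\lesssim\Omega(\eta)$ for every $N$.
\end{proposition}

\begin{proof}
Let $\ell=\lfloor\eps'\log(1/\eta)\rfloor$, where $\eps'>0$ is small and will be fixed below. Put $v_j=Tf^jv$. Let $G_\ell$ be the function given by Lemma~\ref{l=grid} for $(f^\ell x,v_\ell)$. For $j<\ell$, define
\[
G_j(y)=A(y)^{-1}G_{j+1}(fy),\qquad y\in\W^s_1(f^jx).
\]
By Lemma~\ref{l=delta}(1) and the equivariance of $H$, there are constants $\eps,C>0$, independent of the small number $\eps'$, such that
\[
G_j(y)-\Delta(y,H_{f^jx,y}v_j)=O\big(\Omega(\eta)\eta^\eps e^{C\ell}\big)\qquad(0\le j\le\ell).
\]
Fix $\eps'$ so small that this is negligible and that $|v_\ell|\ge\eta^2$. Then
\[
\|G_j\|_0\lesssim\Omega(\eta)e^{b\chi j}.
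\]
The function $G_\ell$ has bounded derivatives of all orders, and $\Omega(\eta)\gtrsim\eta^b$. So \eqref{e=interp}, with $N'$ large, gives for each $N$
\[
\|G_\ell\|_N\lesssim\Omega(\eta)e^{b\chi\ell}\eta^{-\eps'}\lesssim\Omega(\eta)e^{(b\chi+1)\ell}.
\]

The matrix $A^{-1}$ is uniformly smooth along leaves. By the chain rule,
\[
\|G_j\|_N\le\|A^{-1}\|_0\,e^{-\lambda N}\|G_{j+1}\|_N+C_N\|G_{j+1}\|_{N-1}.
\]
For $N$ large, this and \eqref{e=interp} give
\[
\|G_j\|_N\le e^{-(b\chi+2)}\|G_{j+1}\|_N+C_N'\|G_{j+1}\|_0.
\]
Iterating, we find $\|G_0\|_N\lesssim\Omega(\eta)\big(e^{-\ell}+\sum_{j\ge0}e^{-2j}\big)$. Take $G=G_0$.
\end{proof}

\section{Recurrence of the linear holonomy}\label{s=rec}

The holonomy $H_{x,y}$ may be unbounded as $y$ ranges over a stable leaf. We show that on many leaves it is nevertheless bounded on a large set. This is the only place where the bound on $\det Tf$ is used. Put $\rho_n=e^{-\sigma\lambda n}$.

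\begin{definition}\label{d=rec}
A point $x$ is \emph{$s$-recurrent} if there is $C>0$ such that the following holds for all large $n$. The points $f^ny\in\W^s_{\rho_n}(f^nx)$ for which
\begin{equation}\label{e=good}
\|H_{x,y}\|\le C\qquad\text{and}\qquad\|A_n(x)^{-1}A_n(y)\|\le Ce^{2\chi n}
\end{equation}
fill a proportion at least $\rho_n^{4p^2}$ of the volume of $\W^s_{\rho_n}(f^nx)$.
\end{definition}

\begin{proposition}\label{p=rec}
On every unstable leaf, almost every point is $s$-recurrent.
\end{proposition}

\begin{proof}
Fix a unit disc $B$ in an unstable leaf, and write $|\cdot|$ for its volume. Let $n$ be large and $\rho=\rho_n$. We have $e^{8\chi n}\le\rho^{-\theta}$. Let $J^s_n$ and $J^u_n$ be the Jacobians of $f^n$ along $E^s$ and $E^u$. Definition~\ref{d=nn} gives
\begin{equation}\label{e=jac}
J^s_nJ^u_n\gtrsim e^{-m\chi n}.
\end{equation}
Write $d_n(y,y')=\max_{0\le i\le n}d(f^iy,f^iy')$. Since $\rho$ is exponentially small, each of the quantities $J^s_n$, $J^u_n$ and $|\det A_n|$ varies by a bounded factor on a $d_n$-ball of radius $O(\rho)$.

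\smallskip
\noindent{\bf Step 1: classes.}
Sort the points $x\in B$ into classes. We record the cube of side $\rho^2$ that contains $(f^nx,a_n(x))\in\RR^p\times\RR^{p\times p}$, and the integer part of $\log|\det A_n(x)|$. There are $O(\rho^{-(3p^2+2p+1)})$ classes. Call a class \emph{heavy} if its volume is at least $\rho^{3p^2+2p+2}$. The other classes have total volume $O(\rho_n)$, which is summable in $n$. So almost every $x\in B$ lies in a heavy class for all large $n$. Fix $x$ in a heavy class $E$.

\smallskip
\noindent{\bf Step 2: shadowing gives bounded holonomy.}
Suppose that $f^ny\in\W^s_\rho(f^nx)$ and that $d_n(y,x')<\rho$ for some $x'\in E$. Telescoping gives $a_n(y)-a_n(x')=O(n\rho^\theta e^{\chi n})$, while $a_n(x')-a_n(x)=O(\rho^2)$. By \eqref{e=H}, $H_{f^nx,f^ny}$ is $O(\rho^\theta)$-close to the inclusion of $E^c_{f^nx}$ in $\RR^p$. Hence, for a unit vector $v\in E^c_x$,
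\[
H_{x,y}v=a_{-n}(f^ny)\,H_{f^nx,f^ny}\,a_n(x)v=\Pi_yv+O(n\rho^\theta e^{2\chi n})=O(1).
\]
Moreover, $|\det A_n(y)|$ and $|\det A_n(x)|$ have bounded ratio, and both matrices have condition number at most $e^{\chi n}$. So $y$ satisfies \eqref{e=good}.

\smallskip
\noindent{\bf Step 3: counting shadowing points.}
Let $Z\subset E$ be a maximal set whose points are at mutual $d_n$-distance greater than $2\rho$. The points of $B$ within $d_n$-distance $2\rho$ of $x'\in Z$ are sent by $f^n$ into $\W^u_{O(\rho)}(f^nx')$. Therefore
\begin{equation}\label{e=cover}
|E|\lesssim\sum_{x'\in Z}J^u_n(x')^{-1}.
\end{equation}

Let $x'\in Z$, and apply Lemma~\ref{l=disc} to the disc centered at $x'$ and parallel to $E^{cu}_{x'}$. The resulting disc through $f^nx'$ has radius $r_0e^{-2\chi n}$, which is much larger than $d(f^nx,f^nx')=O(\rho^2)$. So it meets $\W^s_{O(\rho^2)}(f^nx)$ at a point $f^ny'$. By the same lemma, $d_n(y',x')\lesssim\rho^2e^{2\chi n}=o(\rho)$.

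Every point of $\W^s_{\rho/2}(y')$ is thus within $d_n$-distance less than $\rho$ of $x'$. It follows that the sets $f^n\W^s_{\rho/2}(y')$, for different $x'\in Z$, are disjoint. They lie in $\W^s_\rho(f^nx)$, and by Step~2 their preimages satisfy \eqref{e=good}. The set attached to $x'$ fills a proportion $\gtrsim J^s_n(x')$ of $\W^s_\rho(f^nx)$. By \eqref{e=jac} and \eqref{e=cover}, together they fill a proportion
\[
\gtrsim\sum_{x'\in Z}J^s_n(x')\gtrsim e^{-m\chi n}|E|\ge\rho^{3p^2+2p+2+m}.
\]
Since $2p+2+m<p^2$, this exceeds $\rho^{4p^2}$ for large $n$.
\end{proof}

\section{Saturation of the blow-up}\label{s=sat}

\subsection{The blow-up}

Let $\delta_k$ be as in Lemma~\ref{l=scale}(3). Limits in $k$ are taken along a fixed nonprincipal ultrafilter. A boldface letter $\bx=(x_k)$ denotes a sequence in $M$, and the plain letter $x$ denotes its limit. For $v\in T_xM$, choose $v_k\in T_{x_k}M$ tending to $v$, and set
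\[
g(\bx,v)=\lim_k\frac{\Delta(x_k,\delta_kv_k)}{\Omega(\delta_k)}.
\]
By Lemma~\ref{l=compare}(2), this does not depend on the choice of $v_k$. A priori it does depend on the sequence $\bx$, and not only on $x$. By Lemmas~\ref{l=scale} and~\ref{l=delta},
\begin{gather}
g(\bx,v)=O(w(|v|)),\label{e=gbound}\\
g(f\bx,Tf\,v)=A(x)g(\bx,v),\qquad g(\bx,v)=g(\bx,\Pi_xv).\label{e=ginv}
\end{gather}

Write $\by\in\W^s(\bx)$ if $y_k\in\W^s(x_k)$, at bounded leaf distance from $x_k$. In this case $y\in\W^s(x)$, and every point of $\W^s(x)$ arises in this way.

\begin{lemma}\label{l=gleaf}
Let $v\in E^c_x$. For $\by\in\W^s(\bx)$, the value $g(\by,H_{x,y}v)$ depends on $\by$ only through $y$. Denote it by $g_{\bx,v}(y)$. On $\W^s_1(x)$ we have $\|g_{\bx,v}\|_N\lesssim w(|v|)$ for every $N$. Moreover,
\[
g_{f\bx,Tfv}(fy)=A(y)\,g_{\bx,v}(y).
\]
\end{lemma}

\begin{proof}
We may assume $v\ne0$. Apply Proposition~\ref{p=leaf} to $(x_k,\delta_k\Pi_{x_k}v)$, obtaining functions $G_k$. The functions $G_k/\Omega(\delta_k)$ are $O(w(|v|))$ in every $C^N$ norm. They are defined on the discs $\W^s_1(x_k)$, which converge smoothly to $\W^s_1(x)$. So they converge smoothly to a function on $\W^s_1(x)$. If $y_k\in\W^s_1(x_k)$, the value of this function at $y$ is $g(\by,H_{x,y}v)$. For a general $\by\in\W^s(\bx)$, first apply an iterate of $f$ and use \eqref{e=ginv}. The last formula also follows from \eqref{e=ginv}.
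\end{proof}

\subsection{Excluding growth}

We need an elementary inequality on the propagation of smallness.

\begin{lemma}\label{l=small}
Let $B$ be a Euclidean ball of radius $\rho$, and let $E\subset B$ fill a proportion at least $\nu$ of its volume. For $N\ge1$ and $\psi\in C^N(B,\RR^d)$,
\[
\sup_B|\psi|\lesssim\nu^{-N}\sup_E|\psi|+\rho^N\sup_B\|D^N\psi\|.
\]
\end{lemma}

\begin{proof}
Given $z\in B$, polar coordinates at $z$ provide a line through $z$ that meets $E$ in a set of length $\gtrsim\nu\rho$. Choose $N$ points of this set at mutual distances $\gtrsim\nu\rho$. Apply Lagrange's interpolation formula with remainder at $z$ to each component of $\psi$.
\end{proof}

Call a pair $(\bx,v)$, with $v\in E^c_x$, \emph{$s$-saturated} if
\[
g(\by,H_{x,y}v)=P_{x,y}\,g(\bx,v)\qquad\text{for all }\by\in\W^s(\bx).
\]

\begin{lemma}\label{l=dichotomy}
If $(\bx,v)$ is not $s$-saturated, then $y\mapsto P_{y,x}\,g_{\bx,v}(y)$ is unbounded on $\W^s(x)$, and $x$ is not $s$-recurrent.
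\end{lemma}

\begin{proof}
Define $\psi_n=A_n(x)^{-1}g_{f^n\bx,Tf^nv}$ on $\W^s_1(f^nx)$. Thus
\begin{equation}\label{e=psi}
\psi_n(f^ny)=A_n(x)^{-1}A_n(y)\,g_{\bx,v}(y).
\end{equation}
By Lemma~\ref{l=gleaf}, $\|\psi_n\|_N\lesssim e^{Cn}$ for every $N$, where $C$ does not depend on $N$. Let
\[
\beta=\limsup_{n\to\infty}\frac1n\log\|\psi_n\|_0\le C.
\]
By \eqref{e=interp},
\begin{equation}\label{e=beta}
\|\psi_n\|_N\lesssim e^{\beta'n}\qquad\text{for every $N$ and every }\beta'>\max\{\beta,0\}.
\end{equation}

Suppose that $\beta<\lambda/2$, and fix $y\in\W^s(x)$. By \eqref{e=beta}, the difference $\psi_n(f^ny)-\psi_n(f^nx)$ tends to $0$. By \eqref{e=psi}, its limit is $P_{y,x}g_{\bx,v}(y)-g(\bx,v)$. So $(\bx,v)$ is $s$-saturated, contrary to hypothesis. Hence $\beta\ge\lambda/2$.

For $f^ny\in\W^s_1(f^nx)$ we have
\[
P_{y,x}\,g_{\bx,v}(y)=A_n(x)^{-1}P_{f^ny,f^nx}A_n(x)\,\psi_n(f^ny),
\]
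and this has norm $\gtrsim e^{-\chi n}|\psi_n(f^ny)|$. Since $\beta>\chi$, the first assertion follows.

Now suppose that $x$ is $s$-recurrent. Let $M_n$ be the supremum of $|\psi_n|$ on $\W^s_{\rho_n}(f^nx)$, and let $\beta_*=\limsup\frac1n\log M_n$. We bound $\beta_*$ from both sides, using $\chi\le\sigma\lambda\le2\sigma\beta$.

For the lower bound, let $n'=\lfloor(1-\sigma)n\rfloor$ and $j=n-n'$. Then $f^j$ maps $\W^s_1(f^{n'}x)$ into $\W^s_{\rho_n}(f^nx)$. For $z\in\W^s_1(f^{n'}x)$,
\[
\psi_n(f^jz)=A_{n'}(x)^{-1}\big[A_j(f^{n'}x)^{-1}A_j(z)\big]A_{n'}(x)\,\psi_{n'}(z).
\]
The matrix in brackets has bounded inverse, so $M_n\gtrsim e^{-\chi n}\|\psi_{n'}\|_0$. As $n$ varies, $n'$ takes every large integer value. Therefore
\begin{equation}\label{e=lower}
\beta_*\ge(1-\sigma)\beta-\chi\ge(1-3\sigma)\beta.
\end{equation}

For the upper bound, note that $\psi_n=O(e^{2\chi n})$ on the set of Definition~\ref{d=rec}, by \eqref{e=good}, \eqref{e=gbound} and \eqref{e=psi}. Apply Lemma~\ref{l=small} in normal coordinates on the leaf, with $\nu$ comparable to $\rho_n^{4p^2}=e^{-\lambda n/12}$. Using \eqref{e=beta}, we obtain for every $N\ge1$
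\[
\beta_*\le\max\{2\chi+N\lambda/12,\ \beta-N\sigma\lambda\}.
\]
Take $N=\lfloor6\beta/\lambda\rfloor$. Since $\lambda\le2\beta$, we have $4\beta\le N\lambda\le6\beta$. Hence
\[
\beta_*\le\max\{\tfrac12+4\sigma,\ 1-4\sigma\}\,\beta=(1-4\sigma)\beta.
\]
This contradicts \eqref{e=lower}.
\end{proof}

Recurrence holds only on some leaves, but the conclusion extends to all of them.

\begin{proposition}\label{p=sat}
Every pair $(\bx,v)$ with $v\in E^c_x$ is $s$-saturated. The same holds with $u$ in place of $s$.
\end{proposition}

\begin{proof}
Let $C_0$ be the supremum of $|g(\bx',v')|$ over all $\bx'$ and all $|v'|\le|v|+1$. It is finite by \eqref{e=gbound}. Suppose that $(\bx,v)$ is not $s$-saturated. By Lemma~\ref{l=dichotomy}, there is $\by\in\W^s(\bx)$ such that, with $u=H_{x,y}v$,
\[
|P_{y,x}\,g(\by,u)|>C_0+1.
\]
By Proposition~\ref{p=rec}, there are $s$-recurrent points $y'\in\W^u_1(y)$ arbitrarily close to $y$. For such a point, choose $\by'\in\W^u(\by)$ with limit $y'$, and let $u'$ be the image of $u$ under the unstable linear holonomy. By the unstable version of Lemma~\ref{l=gleaf}, $g(\by',u')\to g(\by,u)$ as $y'\to y$.

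By continuity of $\W^s$, we can choose $x'\in\W^s(y')$, at bounded leaf distance, with $x'\to x$ as $y'\to y$. Let $\bx'\in\W^s(\by')$ have limit $x'$. The pair $(\by',u')$ is $s$-saturated by Lemma~\ref{l=dichotomy}, so
\[
g(\bx',H_{y',x'}u')=P_{y',x'}\,g(\by',u').
\]
As $y'\to y$, the vector $H_{y',x'}u'$ tends to $v$, so the left side eventually has norm at most $C_0$. The right side tends to $P_{y,x}g(\by,u)$. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t=graph}}\label{s=end}

Accessibility has not yet been used. It enters in the next lemma, whose Baire argument follows \cite{ASV}; compare \cite[Section 4]{W}.

\begin{lemma}\label{l=macro}
The value $g(\bx,v)$ depends only on $x$ and $v$.
\end{lemma}

\begin{proof}
By \eqref{e=ginv} we may assume that $v\in E^c_x$. Fix $o\in M$. Consider the $su$-paths from $o$ with $N$ legs, alternately stable and unstable, each of length at most $1$. Identified with their sequences of corners, they form a compact metric space. Let $\mathcal P$ be the disjoint union of these spaces over $N$. By accessibility, the endpoint map $\pi\colon\mathcal P\to M$ is onto.

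Take a countable base of relatively compact open sets $V\subset\mathcal P$. By Baire's theorem, some $z\in M$ lies on the boundary of none of the compact sets $\pi(\overline V)$. Fix $\gamma\in\mathcal P$ ending at $z$. If $V$ is a basic set containing $\gamma$, then $\pi(\overline V)$ is a neighborhood of $z$. Consequently, any sequence $z_k\to z$ consists of the endpoints of paths $\gamma_k\to\gamma$.

Now fix an $su$-path $\gamma'$ from $x$ to $z$. Given $\bx$ with limit $x$, continuity of the foliations provides paths $\gamma_k'\to\gamma'$ that start at $x_k$. Their endpoints $z_k$ tend to $z$. Follow $\gamma_k'$ and then the reverse of $\gamma_k$, and apply Proposition~\ref{p=sat} to each leg. We obtain
\[
P\,g(\bx,v)=g(\mathbf o,Hv),
\]
where $\mathbf o$ is the constant sequence at $o$. Here $H$ and $P$ are the holonomies along $\gamma'$ followed by the reverse of $\gamma$. They do not depend on $\bx$.
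\end{proof}

\smallskip
\noindent{\bf The blow-up vanishes.}
For the geodesic $\gamma(t)=\exp_x(tv)$, the identity $(S^2-1)^K=(S+1)^K(S-1)^K$ for the shift $S$ gives
\[
\Delta(x,2v)=\sum_{j=0}^K\binom Kj\Delta(\gamma(j),\gamma'(j)).
\]
Apply this at $(x_k,\delta_kv_k)$. The $K+1$ sequences of base points all have limit $x$. So Lemma~\ref{l=macro} gives $g(\bx,2v)=2^Kg(\bx,v)$. Since $g(\bx,2^nv)=O(2^{bn})$ by \eqref{e=gbound}, and $b<K$, we conclude that $g\equiv0$.

\smallskip
\noindent{\bf The blow-up does not vanish.}
We use the classical comparison between the $K$-functional and the modulus of smoothness \cite[Chapter 5, \S4]{BS}. For continuous, compactly supported $u$ on $\RR^m$ and $0<\delta\le1$, it states that
\[
\inf_\Psi\big(\|u-\Psi\|_0+\delta^K\|\Psi\|_K\big)\lesssim\sup_{|e|\le\delta}\|\nabla_e^Ku\|_0+\delta^K\|u\|_0.
\]
Apply this to the functions $\xi_i\Phi$, where $\{\xi_i\}$ is a finite smooth partition of unity subordinate to charts. We have $2\omega(\delta_k)\ge\Omega(\delta_k)$ and $\delta_k^K=o(\Omega(\delta_k))$. So for large $k$, some $\xi_i\Phi$ has a $K$th difference of norm $\gtrsim\Omega(\delta_k)$ along a coordinate line, with step at most $\delta_k$.

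This line is a $\delta_k$-map. By Lemma~\ref{l=compare}(3), with $\tilde F(x,t)=\xi_i(x)t$, the corresponding difference of $\Phi$ also has norm $\gtrsim\Omega(\delta_k)$. By Lemma~\ref{l=compare}(2), we may replace the line by its tangent geodesic. We thus obtain points $x_k$ and bounded vectors $v_k$ with $|\Delta(x_k,\delta_kv_k)|\gtrsim\Omega(\delta_k)$. Hence $g(\bx,v)\ne0$.

\smallskip
This contradiction shows that $\Phi$ is $C^\infty$. \qed

\section{Final remarks and further questions}

The bound on $\det Tf$ can be dropped when $f$ is locally accessible in the sense of \cite{KK}. In that case, two sequences with the same limit are joined by paths with boundedly many legs, whose lengths tend to zero. Lemma~\ref{l=macro} then follows directly from Lemma~\ref{l=gleaf}. We do not know whether the bound can be dropped in general. The case our argument misses is that of an unstable leaf whose forward iterates accumulate on a set that is too thin in the stable direction.

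We have not tried to optimize the constant in Definition~\ref{d=nn}. The count in Section~\ref{s=rec} loses a factor governed by the center rates, so we do not expect this method to reach every center bunched system. It remains to decide whether center bunching, or even accessibility alone, implies the conclusion of Theorem~\ref{t=main}, part I. Finally, the proof is by compactness and gives no useful bound on the growth of the derivatives of $\Phi$. In particular it does not settle the question, raised in \cite{W}, of whether analytic data have analytic transfer functions.

\end{document}
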